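# The non-manifold set of a noncollapsed Ricci limit space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the Cheeger–Colding conjecture that a noncollapsed Ricci limit space is a topological manifold away from a set of codimension four. We also disprove the weaker codimension-three conjectures of Kapovitch–Mondino and Naber. In every dimension $n\ge4$, every compact nowhere dense subset of $S^{n-2}$ is bi-Lipschitz equivalent to the non-manifold set of a noncollapsed limit of closed $n$-manifolds of positive Ricci curvature. In particular, this set can have positive $(n-2)$-dimensional Hausdorff measure. In the other direction, we prove that its topological dimension is at most $n-3$ in every noncollapsed $\mathrm{RCD}$ space, away from the boundary. The examples show that this bound is sharp.

## 1. Introduction

A *noncollapsed Ricci limit space* is a pointed Gromov–Hausdorff limit of complete Riemannian $n$-manifolds without boundary satisfying $\mathrm{Ric}\ge-(n-1)$ and $\mathrm{vol}\,B_1(p_i)\ge v>0$. Such limits belong to the larger class of *noncollapsed* $\mathrm{RCD}(\kappa,n)$ spaces, those whose reference measure is $\mathcal H^n$. For such a space $X$, consider the closed set
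$$\mathcal N(X)=\{x\in X:\ x\text{ has no neighbourhood homeomorphic to }\mathbb R^n\}.$$
We write $\dim_H$ for Hausdorff dimension and $\dim$ for topological (covering) dimension.

### Previous results

Cheeger and Colding [CC] proved that $\dim_H\mathcal N(X)\le n-2$ for noncollapsed Ricci limits. Cheeger, Jiang and Naber [CJN] proved that $\mathcal N(X)$ is $(n-2)$-rectifiable, with locally finite $\mathcal H^{n-2}$-measure.

Kapovitch and Mondino [KM] extended the dimension bound to noncollapsed RCD spaces, away from the boundary $\boldsymbol\partial X$. Here $\boldsymbol\partial X$ is the set of points at which some tangent cone has boundary, defined by induction on dimension. It is empty for noncollapsed Ricci limits [KM, Theorem 5.1]. Bruè, Naber and Semola [BNS] obtained regularity up to the boundary.

More is known in special cases.

* For three-dimensional Ricci limits, $\mathcal N(X)=\emptyset$, by Simon and Simon–Topping [Sim, ST]. Bruè, Pigati and Semola [BPS] extended this to limits that split off $\mathbb R^{n-3}$.
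* For three-dimensional noncollapsed RCD spaces without boundary, $\mathcal N(X)$ is discrete, by Deng and Pigati [DP].
* Under two-sided Ricci bounds, $\dim_H\mathcal N(X)\le n-4$, by Cheeger and Naber [ChN].

The blow-down of the Eguchi–Hanson metric shows that codimension four occurs. Menguy [Me] showed that non-manifold points can occur even when all tangent cones are homeomorphic to $\mathbb R^4$. The gap between codimensions two and four is the subject of two conjectures.

* **Codimension four** (Cheeger–Colding [CC, Conjecture 0.7], also attributed to Anderson and Tian; see [KM, BPS]). Every noncollapsed Ricci limit satisfies $\dim_H\mathcal N(X)\le n-4$.
* **Codimension three** (Kapovitch–Mondino [KM, Conjecture 1.8] for RCD spaces; Naber [N, Conjecture 2.3] for Ricci limits). One has $\dim_H(\mathcal N(X)\setminus\boldsymbol\partial X)\le n-3$.

### New results

For $0<\beta<1$, let $Y_\beta=\mathbb R^{n-2}\times C(S^1_\beta)$, where $S^1_\beta$ is the circle of length $2\pi\beta$.

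**Theorem A.** *For every $n\ge4$ there is $\beta_0(n)\in(0,1)$ with the following property. Let $0<\beta<\beta_0$, and let $K\subset S^{n-2}$ be nonempty, compact and nowhere dense. Then there are closed simply connected Riemannian $n$-manifolds $M_i$ with*
$$\mathrm{Ric}_{M_i}\ge n-1,\qquad \mathrm{vol}\,M_i\ge v(n,\beta)>0,$$
*that converge to a compact space $X$ containing a bi-Lipschitz copy of $K$, such that:*

1. *$X\setminus K$ is a smooth Riemannian manifold;*
2. *at every point of $K$ the tangent cone is unique and equal to $Y_\beta$;*
3. *for every neighbourhood $U$ of a point of $K$, the image of $H_2(U;\mathbb Q)\to H_2(X;\mathbb Q)$ is infinite-dimensional.*

*In particular, $\mathcal N(X)=K$.*

Take $K$ to be a Cantor set of positive measure. Then $\mathcal H^{n-2}(\mathcal N(X))>0$. So both conjectures are false in every dimension $n\ge4$, and the exponent $n-2$ in [CC, CJN, KM] is optimal.

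In these examples every tangent cone is unique, is homeomorphic to $\mathbb R^n$, and splits off $\mathbb R^{n-2}$. The stratum $\mathcal S^{n-3}$ is therefore empty. Hence the conjectures also fail when they are phrased in terms of the interior of the complement of $\mathcal S^{n-4}$ or $\mathcal S^{n-3}$.

Our second theorem shows that the codimension-three conjecture becomes true if Hausdorff dimension is replaced by topological dimension.

**Theorem B.** *If $X$ is a noncollapsed $\mathrm{RCD}(\kappa,n)$ space and $n\ge3$, then*
$$\dim\big(\mathcal N(X)\setminus\boldsymbol\partial X\big)\le n-3 .$$

Taking $K=S^{n-3}$ in Theorem A shows that this is sharp for Ricci limits when $n\ge4$. Together, the two theorems give the following.

**Corollary C.** *Let $n\ge4$. Among $n$-dimensional noncollapsed Ricci limit spaces,*
$$\max\dim_H\mathcal N(X)=n-2,\qquad \max\dim\mathcal N(X)=n-3.$$
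*A compact subset of $S^{n-2}$ is homeomorphic to some such $\mathcal N(X)$ if and only if it is nowhere dense.*

### Ideas and their sources

For Theorem A we perturb a convex hypersurface with a sharp codimension-two edge. The edge breaks into infinitely many isolated vertices that accumulate exactly on $K$. Each vertex is at least as sharp as the edge, and any sufficiently sharp vertex of this kind can be replaced by nontrivial topology.

Inserting $\mathbb{CP}^2$'s through long necks is due to Perelman [P], who did it along a circle. Our neck is a version of those of Colding–Naber [CoN] and Burdick [Bu2]. Metric singular sets of Cantor type were constructed by Li and Naber [LN]. Hu, Huang and Liu [HHL] recently constructed a Cantor set of points with non-unique tangent cones in a limit of three-spheres. Collapsed limits with no manifold points are due to Hupp, Naber and Wang [HNW].

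For Theorem B we show that a set of almost constant density and topological dimension $n-2$ must somewhere fill an entire edge at all small scales. We then show that such an edge consists of manifold points. This uses a form of the transformation theorem of [ChN, CJN].

Sections 2–3 prove Theorem A. Sections 4–6 are independent of them and prove Theorem B.

## 2. Replacing a sharp vertex by topology

Put $m=n-1$. Second fundamental forms are taken with respect to the outward normal, so that of a Euclidean ball is positive.

For a metric $dt^2+g_t$, let $S=\frac12g_t^{-1}g_t'$. Regarding the tangential part of the Ricci tensor as an endomorphism, we have
$$
\begin{aligned}
\mathrm{Ric}(\partial_t,\partial_t)&=-\operatorname{tr}S'-\operatorname{tr}S^2,\\
\mathrm{Ric}(\partial_t,e)&=(\operatorname{div}S-d\operatorname{tr}S)(e)\qquad(e\perp\partial_t),\\
\mathrm{Ric}^{\top}&=\mathrm{Ric}(g_t)-S'-(\operatorname{tr}S)S .
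\end{aligned}\tag{1}
$$

We need Perelman's gluing lemma [P] with an arbitrary lower bound.

**Lemma 2.1.** *Glue two manifolds with $\mathrm{Ric}>\kappa$ by an isometry between compact boundary components. Suppose that the sum $J$ of the two second fundamental forms is positive definite. Then the glued metric can be smoothed, keeping $\mathrm{Ric}>\kappa$, by an arbitrarily $C^0$-small change in an arbitrarily small neighbourhood of the seam.*

*Proof.* In normal coordinates the metric is $dt^2+g_t$. Here $g_t$ is continuous and smooth on either side of $t=0$, and $g_t'$ jumps by $-2J$. Convolve $g_t$ in $t$ with $\delta^{-1}\varphi(t/\delta)$, where $\varphi$ is a mollifier that is positive exactly on $(-1,1)$. By (1), the new Ricci tensor is
$$\delta^{-1}\varphi(t/\delta)\big((\operatorname{tr}J)\,dt^2+J\big)+R_\delta,$$
with $R_\delta$ bounded independently of $\delta$.

Where $\varphi(t/\delta)\ge\sqrt\delta$, the first term is large and positive definite. Elsewhere $|t|/\delta\ge1-o(1)$, so all but $o(1)$ of the mass of the mollifier lies on one side of the seam. There $R_\delta$ is within $o(1)$ of the original Ricci tensor, and the first term is nonnegative. Thus $\mathrm{Ric}>\kappa$ for small $\delta$.

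Finally, interpolate back to the original metric in a fixed region $t_0\le|t|\le2t_0$, where the convergence as $\delta\to0$ is smooth. ∎

We use one existence result. For each $n\ge4$ there is a closed simply connected $n$-manifold $P$ with $H_2(P;\mathbb Q)\ne0$ that has a *core metric*. This means that the complement $W$ of an open disc in $P$ has a metric with $\mathrm{Ric}>0$ whose boundary is round and has positive definite second fundamental form. One can take $P=\mathbb{CP}^2$ for $n=4$ [P], $P=\mathbb{CP}^{n/2}$ for even $n$ [Bu1], and $P=S^2\times S^{n-2}$ in general [Bu2, R1, R2]. Fix such a $P$ and $W$.

Call a metric $h$ on $S^m$ **fillable** if $W$ has a metric with $\mathrm{Ric}>0$ whose boundary is isometric to $h$ and has all principal curvatures greater than $1$. By scaling down the core metric, we find $\beta_0\in(0,1)$ such that
$$\text{every round metric on $S^m$ of volume at most }\beta_0|S^m|\text{ is fillable.}\tag{2}$$
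Here $|S^m|$ is the volume of the unit sphere. This is the $\beta_0$ of Theorem A.

**Lemma 2.2.** *Let $h_s$, $s\in[0,1]$, be a smooth family of metrics on $S^m$ with constant volume and $\mathrm{Ric}(h_s)>m-1$. If $h_0$ is fillable, then so is $h_1$.*

*Proof.* By Moser's theorem we may assume that the volume form is independent of $s$. Then $A=\frac12h_s^{-1}\partial_sh_s$ is trace-free. Choose $\lambda>1$ such that $\mathrm{Ric}(h_s)>(m-1)\lambda^2$ for all $s$, and such that the given filling of $h_0$ has principal curvatures greater than $\lambda$.

For small $\tau>0$, put $\mu=\tau^{3/2}$ and $\phi(t)=\lambda t^{1-\mu}$. Consider the neck
$$dt^2+\phi(t)^2h_{\tau\log t},\qquad 1\le t\le e^{1/\tau}.$$
We have $tS=(1-\mu)I+\tau A$ and $\lambda e^{-\sqrt\tau}\le\phi/t\le\lambda$. For unit tangential vectors $e$, formula (1) gives, uniformly as $\tau\to0$,
$$
\begin{aligned}
t^2\,\mathrm{Ric}(\partial_t,\partial_t)&=m\mu(1-\mu)-\tau^2\operatorname{tr}A^2,\\
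t^2\,\mathrm{Ric}(\partial_t,e)&=O(\tau),\\
t^2\,\mathrm{Ric}^\top&=\lambda^{-2}\mathrm{Ric}(h_s)-(m-1)I+o(1).
\end{aligned}
$$
The last expression is uniformly positive definite. Since $\tau^2=o(\mu)$, the neck has $\mathrm{Ric}>0$ for small $\tau$.

Its inner boundary has metric $\lambda^2h_0$ and principal curvatures $-1+o(1)$. The filling of $h_0$, with lengths multiplied by $\lambda$, has the same boundary metric and principal curvatures greater than $1$. Glue the two by Lemma 2.1, and divide all lengths by $\phi(e^{1/\tau})$. The resulting boundary has metric $h_1$ and principal curvatures $\lambda+o(1)>1$. ∎

From now on fix $\beta<\beta_0$, and define $L>0$ by $\beta=(1+L^2)^{-1/2}$. In coordinates $(t,x,z)\in\mathbb R\times\mathbb R^{n-2}\times\mathbb R^2$, the hypersurface $\{t=L|z|\}$ is intrinsically isometric to $Y_\beta$.

**Lemma 2.3.** *Let $Q(x,z)$ be a positive definite quadratic form with $Q\ge L^2|z|^2$. Then the link $\{t=\sqrt Q\}\cap S^n$ is fillable.*

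*Proof.* The hypersurfaces $\Sigma_s=\{t=s\sqrt Q\}\cap S^n$, $s\in[0,1]$, form a smooth family of $m$-spheres, and $\Sigma_0$ is an equator. For $s>0$, the second fundamental form of $\Sigma_s$ in $S^n$ is definite. So its sectional curvatures exceed $1$.

By Crofton's formula, boundary area is monotone under inclusion of convex subsets of a hemisphere. Therefore
$$|\Sigma_1|\le|\Sigma_s|,\qquad |\Sigma_1|\le\big|\{t=L|z|\}\cap S^n\big|=\beta|S^m| .$$
Rescale each $\Sigma_s$ to have volume $|\Sigma_1|$. The scale factor is at most $1$, and it is less than $1$ at $s=0$. Hence all the rescaled metrics have $\mathrm{Ric}>m-1$. The initial one is fillable by (2), so Lemma 2.2 applies. ∎

The point of this lemma is that $Q$ may be arbitrarily close to the degenerate form $L^2|z|^2$.

**Proposition 2.4.** *Let $Z\subset\mathbb R^{n+1}$ be a convex hypersurface that is smooth, with $\mathrm{Ric}>\kappa$, in a punctured neighbourhood of $p\in Z$. Suppose that as $s\to0$, the dilations $s^{-1}(Z-p)$ converge to a cone as in Lemma 2.3, smoothly away from the vertex. Then for every $\delta>0$, a disc neighbourhood $D$ of $p$ can be replaced by a copy $W'$ of $W$ so that:*

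* *the new metric is smooth and has $\mathrm{Ric}>\kappa$ on a neighbourhood of $W'$;*
* *both $D$ and $W'$ have intrinsic diameter less than $\delta$.*

*Proof.* Let $D_s$ be the intersection of $Z$ with the closed Euclidean ball of radius $s$ about $p$. The gradient of $|\cdot-p|$ on $Z$ has norm tending to $1$ at $p$. So for small $s$, the set $D_s$ is a disc of intrinsic diameter $O(s)$. After dilation by $s^{-1}$, its boundary metric converges smoothly to the link, and its principal curvatures tend to $1$.

Let $g$ be a filling of the link. Add to $g$ the difference of the boundary metrics, cut off in a collar. This gives metrics $g_s$ on $W$ that converge smoothly to $g$ and have boundary isometric to $s^{-1}\partial D_s$.

For small $s$, the metric $s^2g_s$ has $\mathrm{Ric}\ge cs^{-2}>\kappa$ and diameter $O(s)$. Its second fundamental form exceeds that of $D_s$. Glue it to $Z\setminus\operatorname{int}D_s$ by Lemma 2.1, changing nothing outside $D_{2s}$, and take $D=D_{2s}$. ∎

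## 3. Proof of Theorem A

We use the following classical fact. If convex sets converge to a convex set with nonempty interior, then the intrinsic metrics of their boundaries converge locally uniformly; see [BBI, §10.2].

### 3.1. The convex hypersurfaces

Write points of $\mathbb R^{n+1}$ as $(y,z)\in\mathbb R^{n-1}\times\mathbb R^2$, and regard $K\subset S^{n-2}\subset\mathbb R^{n-1}\times\{0\}$. Put $\varepsilon_0=1/(10+10L)$.

Since $K$ is nowhere dense, there are distinct points $p_j\in S^{n-2}\setminus K$, $j\ge1$, whose set of accumulation points is exactly $K$. Choose $0<r_j\le2^{-j}\varepsilon_0$ so that the closed balls $\bar B(p_j,2r_j)$ are pairwise disjoint and miss $K$. Let $\chi_j$ be a smooth function on $\mathbb R^{n-1}$ that equals $1$ on $\bar B(p_j,r_j)$ and is supported in $B(p_j,2r_j)$.

Every closed set is the zero set of a nonnegative smooth function of arbitrarily small $C^2$ norm. Choose such a function $\nu_\infty$ with zero set $K\cup\bigcup_j\bar B(p_j,r_j)$. By adding small functions of the same kind, choose $\nu_i\ge0$ with zero set $\bigcup_{j\le i}\bar B(p_j,r_j)$, such that $\nu_i\to\nu_\infty$ uniformly. For $i\in\mathbb N\cup\{\infty\}$, define
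$$V_i(y)=\Big(\sum_{j=1}^\infty\varepsilon_j\chi_j(y)(y-p_j),\ \nu_i(y)\Big)\in\mathbb R^{n-1}\times\mathbb R .$$
We take the numbers $\varepsilon_j>0$ and the functions $\nu_i$ so small that the series converges in every $C^l$ and
$$|V_i|,\ \|DV_i\|,\ \|D^2V_i\|\le\varepsilon_0.$$
Note that $V_\infty$ and $DV_\infty$ vanish on $K$. Set
$$F_i(y,z)=|y|^2+|z|^2+2L\sqrt{|z|^2+|V_i(y)|^2},\qquad Z_i=\{F_i=1\}.$$

**Convexity.** The square root is the supremum, over unit vectors $e$, of the functions $\langle e,(z,V_i(y))\rangle$. Each of these is $1$-Lipschitz and has Hessian at least $-\varepsilon_0$. Hence $F_i-\frac12(|y|^2+|z|^2)$ is convex, and $F_i$ is $(2+2L)$-Lipschitz on the unit ball. Also $F_i(0)\le1/5$.

Thus $Z_i$ bounds a convex body that lies in the closed unit ball and contains $B(0,2\varepsilon_0)$. These bodies converge to the one bounded by $Z_\infty$.

**Curvature.** The function $F_i$ is smooth except where $z=0$ and $V_i(y)=0$. For finite $i$, these points are $p_1,\dots,p_i$. For $i=\infty$, they form the set $K\cup\{p_j\}_{j\ge1}$. They all lie on $Z_i$.

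Elsewhere on $Z_i$ the principal curvatures are at least $(2+2L)^{-1}$. The Gauss equation therefore gives
$$\mathrm{Ric}>\kappa:=(2+2L)^{-2}.$$

**The vertices.** Let $j\le i$, and write $y=(1-t)p_j+x$ with $x\perp p_j$. On the ball $B(p_j,r_j)\subset\mathbb R^{n+1}$,
$$F_i-1=2\Big(-t+L\sqrt{|z|^2+\varepsilon_j^2(t^2+|x|^2)}\Big)+t^2+|x|^2+|z|^2 .$$
In particular, $U_j:=Z_i\cap B(p_j,r_j)$ does not depend on $i\ge j$.

The expression in large parentheses is homogeneous of degree one and smooth away from the origin. Its $t$-derivative is at most $-1+L\varepsilon_j<0$. So the blow-ups of $Z_i$ at $p_j$ converge, smoothly away from the vertex, to the cone $\{t=\sqrt{Q_j}\}$, where
$$Q_j=\frac{L^2\big(|z|^2+\varepsilon_j^2|x|^2\big)}{1-L^2\varepsilon_j^2}\ \ge\ L^2|z|^2 .$$
Thus Proposition 2.4 applies at $p_j$.

**The points of $K$.** At $q\in K$ we have $V_\infty(q)=0$ and $DV_\infty(q)=0$. In the analogous coordinates,
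$$F_\infty-1=2(-t+L|z|)+o(|(t,x,z)|).$$
The blow-ups of the convex body at $q$ converge to $\{t\ge L|z|\}$. Hence $Z_\infty$ has the unique tangent cone $Y_\beta$ at $q$.

### 3.2. The manifolds

Apply Proposition 2.4 at each $p_j$ with $\delta_j=2^{-j-1}r_j$. This replaces a disc $D_j\subset U_j\cap B(p_j,r_j/2)$ by a copy $W_j$ of $W$. We use the same replacement in every $Z_i$ with $i\ge j$.

Let $M_i$ be $Z_i$ after the surgeries at $p_1,\dots,p_i$. It is a smooth closed manifold with $\mathrm{Ric}>\kappa$. Topologically it is a connected sum of $i$ copies of $P$, so it is simply connected. Monotonicity of the area of convex hypersurfaces gives
$$\mathrm{vol}\,M_i\ge|S^n|\Big((2\varepsilon_0)^n-\sum_jr_j^n\Big)\ge|S^n|\,\varepsilon_0^n .$$
A fixed rescaling now gives the curvature and volume bounds in Theorem A.

### 3.3. The limit

Let $(X_l,d_l)$ be $Z_\infty$ after the first $l$ surgeries, with its length metric. Thus $X_0=Z_\infty$. For points $a,b$ common to $X_{j-1}$ and $X_j$,
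$$|d_j(a,b)-d_{j-1}(a,b)|\le\delta_j.\tag{3}$$
To see this, take a shortest path in either space. Replace the part between its first and last points in $D_j$ by a path in $W_j$, or conversely.

If $a\notin U_j$, then a path from $a$ of length less than $r_j/2$ cannot reach the surgery region. So the two distances agree whenever either is less than $r_j/2$. Together with (3), this gives
$$(1+2^{-j})^{-1}d_{j-1}(a,b)\le d_j(a,b)\le(1+2^{-j})\,d_{j-1}(a,b)\qquad(a\notin U_j).\tag{4}$$

Define
$$X=\Big(Z_\infty\setminus\bigcup_j\operatorname{int}D_j\Big)\cup\bigcup_jW_j,\qquad d=\lim_{l\to\infty}d_l .$$
Each point of $X$ belongs to $X_l$ and lies outside $U_l$ for all large $l$. By (4), the limit $d$ exists and is a metric. On $K$ it is bi-Lipschitz equivalent to $d_0$, and hence to the Euclidean distance.

By (3), the convergence is uniform on the first set in the union, so that set is $d$-compact. The compact sets $W_j$ meet it and have diameters tending to zero. Thus $X$ is compact.

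**Convergence.** Let $\pi_l:X\to X_l$ send $\operatorname{int}W_j$ to a point of $\partial D_j$ for each $j>l$, and let it fix all other points. By (3), the distortion of $\pi_l$ is at most $3\sum_{j>l}\delta_j$, and its image is dense up to the same error. The same estimate compares $M_i$ with the space $M_{i,l}$ obtained from $Z_i$ by only the first $l$ surgeries. So it suffices to show that $M_{i,l}\to X_l$ as $i\to\infty$, for each fixed $l$.

Radial projection $Z_i\to Z_\infty$ has distortion tending to zero and is the identity on $U_1,\dots,U_l$. It therefore induces a bijection $M_{i,l}\to X_l$. Subdivide a shortest path in either space into arcs of length at most $\frac1{100}\min_{j\le l}r_j$, their number being bounded independently of $i$. Each arc is of one of two types:

* it lies in one of the modified regions $U_j$, which are the same in both spaces;
* it is so far from the surgery regions that the distance between its endpoints, and between their images, can be computed in $Z_i$ and $Z_\infty$.

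Summing over the arcs shows that the distortion of the bijection tends to zero. Hence $M_i\to X$.

**Proof of assertion 1.** The discs $D_j$ accumulate only on $K$. So each point of $X\setminus K$ has a neighbourhood in which the distances $d_l$ are eventually constant. This neighbourhood is isometric to an open subset of the smooth part of some $X_l$.

**Proof of assertion 2.** Fix $q\in K$. By (4), distances from $q$ in all the spaces $X_j$ are uniformly comparable. The $j$th surgery region is at distance at least $r_j/2$ from $q$. Hence only surgeries with $r_j\le Cr$ can affect distances in $B_r(q)$. The map $\pi_0$ therefore identifies the $r$-balls about $q$ in $X$ and in $Z_\infty$ up to an error of at most
$$C\sum_{r_j\le Cr}\delta_j\le C'r\sum_{r_j\le Cr}2^{-j}=o(r).$$
So $X$ has the same tangent cone at $q$ as $Z_\infty$, namely $Y_\beta$.

**Proof of assertion 3.** Collapsing the complement of $\operatorname{int}W_j$ gives a continuous map $X\to W_j/\partial W_j\cong P$. Its restriction to $W_j$ induces an isomorphism on $H_2$, since $n\ge4$. It is constant on every other $W_{j'}$. Therefore nonzero classes chosen in the groups $H_2(W_j;\mathbb Q)$ are linearly independent in $H_2(X;\mathbb Q)$.

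Every neighbourhood of a point of $K$ contains infinitely many $W_j$. This proves assertion 3. In particular, no point of $K$ has a contractible neighbourhood, and so $\mathcal N(X)=K$. ∎

## 4. A dichotomy for almost Euclidean sets

This section concerns metric spaces only. Let $E$ be a compact metric space and let $k\ge1$. Write $\bar B_r(x)=\{d(x,\cdot)\le r\}$ and $S_r(x)=\{d(x,\cdot)=r\}$.

An **$\varepsilon$-chart at $(x,r)$** is a continuous map $\pi:\bar B_r(x)\to\mathbb R^k$ with $\pi(x)=0$ and
$$\big||\pi(a)-\pi(b)|-d(a,b)\big|\le\varepsilon r\qquad\text{for all }a,b.$$
We assume nothing about the size of its image. A discontinuous map with this property can be made continuous by a partition of unity at scale $\varepsilon r$, at the cost of replacing $\varepsilon$ by $5\varepsilon$.

**Proposition 4.1.** *There is $\varepsilon=\varepsilon(k)>0$ with the following property. Suppose that $E$ has an $\varepsilon$-chart at every $(x,r)$ with $r\le r_0$, and that $\dim E\ge k$. Then there are $x_0\in E$ and $r_1\in(0,r_0]$ such that, for all $x\in B_{r_1}(x_0)$ and $r\le r_1$, the image of every $\varepsilon$-chart at $(x,r)$ contains $B_{r/2}(0)$.*

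*Proof.* All maps in this proof are continuous, and $C$ depends only on $k$. We use Borsuk's homotopy extension theorem: whether a map from a closed subset to $\mathbb R^k\setminus\{0\}$ extends over the whole space depends only on its homotopy class.

Call a pair $(x,r)$ with $r\le r_0$ *inessential* if, for some $\varepsilon$-chart $\pi$ at $(x,r)$, the restriction $\pi|_{S_r(x)}$ extends to a map $\bar B_r(x)\to\mathbb R^k\setminus\{0\}$. Otherwise call it *essential*. We first claim the following, for small $\varepsilon$.

> $(*)$ Let $(y,s)$ be inessential. Let $\pi:\bar B_s(y)\to\mathbb R^k$ have distortion at most $2\sqrt\varepsilon\,s$, and put $v=\pi(y)$. Then $\pi|_{S_s(y)}$ extends to a map $\bar B_s(y)\to\bar B_{2s}(v)\setminus\{v\}$.

Let $\pi_0$ be a chart showing that $(y,s)$ is inessential. Isometries between subsets of $\mathbb R^k$ extend to $\mathbb R^k$. By compactness, for small $\varepsilon$ there is therefore $O\in O(k)$ with $|\pi-v-O\pi_0|\le s/10$. On $S_s(y)$, the linear homotopy from $\pi-v$ to $O\pi_0$ avoids zero. Extend by Borsuk's theorem, and retract radially onto the ball of radius $2s$. This proves $(*)$.

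**Case 1: some pair $(x,r)$ is essential.** Let $\pi$ be any $\varepsilon$-chart at $(x,r)$. Every map $g:\bar B_r(x)\to\mathbb R^k$ that agrees with $\pi$ on $S_r(x)$ has image containing $B_{r/2}(0)$. Indeed, if $g$ omitted a point $v$ of this ball, then $g-v$ would be a nowhere vanishing extension of $(\pi-v)|_{S_r(x)}$. But this restriction is homotopic to $\pi|_{S_r(x)}$ in $\mathbb R^k\setminus\{0\}$.

Now let $y\in B_{r/4}(x)$ and $s\in[r/4,r/2]$. If $(y,s)$ were inessential, we could use $(*)$ to modify $\pi$ on $\bar B_s(y)$. The resulting map would omit $\pi(y)\in B_{r/2}(0)$, which is impossible. So $(y,s)$ is essential.

Iterating with centre $y$ shows that $(y,s)$ is essential for all $s\le r/2$. The conclusion holds with $x_0=x$ and $r_1=r/4$.

**Case 2: every pair is inessential.** We show that $\dim E\le k-1$, which is a contradiction. By Alexandroff's criterion [HW, Chapter VI, §1], it suffices to approximate every map $f:E\to\mathbb R^k$ uniformly by maps omitting $0$. By approximation and scaling, we may assume that $f$ is $1$-Lipschitz. Fix any $r\le r_0/5$. We find a nowhere vanishing map within $Cr$ of $f$.

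*Step 1. For any $2$-Lipschitz map $f:E\to\mathbb R^k$ and any $x\in E$, there is $g:\bar B_r(x)\to\mathbb R^k\setminus\{0\}$ with $|g-f|\le C\sqrt\varepsilon\,r$.*

Take an $\varepsilon$-chart $\pi$ at $(x,2r)$, and put $s=\sqrt\varepsilon\,r$. Tile $\mathbb R^k$ by cubes of side $10s$. For each cube centre $v$ lying in $\pi(\bar B_r(x))$, choose a preimage $y_v\in\bar B_r(x)$, and modify $\pi$ on $\bar B_s(y_v)$ using $(*)$. These balls are disjoint.

On $\bar B_r(x)$ the modified map omits every cube centre. Projecting radially in each cube, we obtain a map $\pi'$ from $\bar B_r(x)$ to the $(k-1)$-skeleton, with $|\pi'-\pi|\le Cs$.

Define $G:\mathbb R^k\to\mathbb R^k$ componentwise by
$$G_l(v)=\inf_{a\in\bar B_r(x)}\big(f_l(a)+2|v-\pi(a)|\big).$$
Then $G$ is $C$-Lipschitz and $|G\circ\pi-f|\le C\varepsilon r$ on $\bar B_r(x)$. The image of the skeleton under $G$ has measure zero. Choose $w$ outside this image with $|w|\le s$, and take $g=G\circ\pi'-w$.

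*Step 2. We make $f$ quantitatively nonzero on a system of spheres.*

Let $\{x_i\}$ be a maximal $r/2$-separated set in $E$, and put $S_i=S_r(x_i)$. The charts at scale $5r$ bound the number of points $x_j$ within $5r$ of any $x_i$. Hence the points can be divided into $M=M(k)$ classes, each of which is $5r$-separated.

For $\varepsilon\le\lambda\le1$, the chart at $(x_i,r)$ shows that $S_i$ is covered by $C\lambda^{1-k}$ sets of diameter at most $2\lambda r$. If $f$ is $2$-Lipschitz, the $\lambda r$-neighbourhood of $f(S_i)$ therefore has volume at most $C\lambda r^k$. So there is $c=c(k)\in(0,1)$ such that, whenever $\eta\le1$ and $\lambda=c\eta^k\ge\varepsilon$, we can find $v_i\in\mathbb R^k$ with
$$|v_i|\le\eta r,\qquad |f-v_i|\ge\lambda r\ \text{ on }S_i .\tag{5}$$

Define $\eta_1=1/(2M)$, $\lambda_l=c\eta_l^k$ and $\eta_{l+1}=\lambda_l/(2M)$. These numbers depend only on $k$, so we may assume that $\varepsilon\le\lambda_M$. Let $\varphi_i:E\to[0,1]$ be $1/r$-Lipschitz, equal to $1$ on $\bar B_r(x_i)$, and zero outside $B_{2r}(x_i)$.

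For $l=1,\dots,M$ in turn, replace the current map $f$ by $f-\sum\varphi_iv_i$. The sum is over the $l$th class, and $v_i$ is given by (5) for the current map, with $\eta=\eta_l$.

Stage $l$ moves $f$ by at most $\eta_lr$ and increases its Lipschitz constant by at most $2\eta_l$. So $f$ remains $2$-Lipschitz, and it moves by at most $r$ in total. The stages after the $l$th move it by at most $\lambda_lr/2$. At the end,
$$|f|\ge\lambda_*r\quad\text{on }\bigcup_iS_i,\qquad\text{where }\lambda_*=\lambda_M/2.$$

*Step 3. We remove the zeros.*

The open sets $Q_i=B_r(x_i)\setminus\bigcup_{j<i}\bar B_r(x_j)$ are disjoint and cover $E\setminus\bigcup_iS_i$. Let $g_i$ be given by Step 1 on $\bar B_r(x_i)$. Let $\chi:E\to[0,1]$ equal $1$ where $|f|\le\lambda_*r/3$ and $0$ where $|f|\ge2\lambda_*r/3$.

Define $\tilde f=f+\chi\,(g_i-f)$ on $Q_i$, and $\tilde f=f$ elsewhere. This map is continuous, because $\chi$ vanishes near every $S_i$. Where $\chi=1$, it equals some $g_i$ and so is nonzero. Elsewhere,
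$$|\tilde f|\ge\lambda_*r/3-C\sqrt\varepsilon\,r>0,$$
provided that $\varepsilon(k)$ is small enough. ∎

## 5. A full edge consists of manifold points

### 5.1. Standard facts

We use the following results on noncollapsed RCD spaces of dimension $n$, with curvature uniformly bounded below.

**(R1) Compactness and volume convergence** [DG2]. A pointed sequence whose unit balls have volume bounded below subconverges to a noncollapsed RCD space. Under pointed Gromov–Hausdorff convergence to a noncollapsed space, the measures $\mathcal H^n$ converge. The density $\Theta(x)=\lim_{r\to0}\mathcal H^n(B_r(x))/(\omega_nr^n)$ lies in $(0,1]$.

**(R2) Cones** [DG1, G, Ke, KL]. Let $Y$ be a noncollapsed $\mathrm{RCD}(0,n)$ space and let $\beta\in(0,1)$. Suppose that
$$\mathcal V=\{y\in Y:\ \mathcal H^n(B_r(y))=\beta\omega_nr^n\text{ for all }r>0\}$$
is nonempty. Then $Y$ is a metric cone about each point of $\mathcal V$. By cone splitting, $Y=\mathbb R^l\times C$ and $\mathcal V=\mathbb R^l\times\{o\}$, where $C$ is a cone with vertex $o$. If $l\ge n-2$, then $Y$ is either $Y_\beta$ or a *wedge*, that is, the product of $\mathbb R^{n-2}$ with a plane sector of angle in $(0,\pi]$.

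**(R3) Reifenberg regularity** [CC; DG2; KM, §3]. For every $\eta>0$ there is $\delta>0$ with the following property. Suppose that $X$ is $\mathrm{RCD}(-\delta,n)$ and $B_4(x)$ is $\delta$-close to a Euclidean ball. Then $B_1(x)$ is a topological $n$-manifold, and every ball $B_s(x')$ with $x'\in B_1(x)$ and $s\le1$ is $\eta s$-close to a Euclidean ball. In particular, points of density $1$ are manifold points.

**(R4) Analysis** [J, AH, MN].

* Bounds on $|u|$ and $|\Delta u|$ give interior Lipschitz bounds for $u$.
* Along a convergent sequence of spaces, a locally uniform limit of functions with $\|\Delta u_i\|_\infty\to0$ is harmonic.
* A harmonic function on a ball in the limit is, on each smaller concentric ball and along a subsequence, a uniform limit of harmonic functions.
* For $r\le1$ there are cutoffs $\psi$, equal to $1$ on $B_r(x)$ and supported in $B_{2r}(x)$, with $r|\nabla\psi|+r^2|\Delta\psi|\le C$.

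### 5.2. A transformation lemma

Let $Y$ be either $\mathbb R^n$ or $Y_\beta$, with vertex $o$. Let $\mathrm{pr}:Y\to\mathbb R^l$ be the projection onto the Euclidean factor, so that $l=n$ or $l=n-2$ respectively. We call $\mathbb R^{n-2}\times\{o\}\subset Y_\beta$ the *spine*.

Fix $\alpha\in(0,1)$, with $1+\alpha<1/\beta$ if $Y=Y_\beta$. Then:
$$\text{a harmonic function on $Y$ of growth $O(R^{1+\alpha})$ is an affine function of }\mathrm{pr}.\tag{6}$$
Indeed, its differences under translations of $\mathbb R^l$ are harmonic and have sublinear growth, so they are constant. Both assertions follow from the gradient estimate. After subtracting a linear function, we are left in the case $Y=Y_\beta$ with a harmonic function on $C(S^1_\beta)$. Its nonconstant Fourier modes have degrees $j/\beta>1+\alpha$, so they vanish.

An *$\eta$-approximation at $(x,r)$* is a map $\Phi:B_r(x)\to B_r(o)\subset Y$ with $\Phi(x)=o$, distortion at most $\eta r$, and $\eta r$-dense image. An $\mathbb R^l$-valued map $u$ is **$\eta$-linear at $(x,r)$** if, for some such $\Phi$,
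$$|u-u(x)-\mathrm{pr}\circ\Phi|\le\eta r\quad\text{on }B_r(x).$$

**Lemma 5.1.** *Given $Y$ and $\eta>0$, there is $\delta>0$ with the following property. Let $X$ be a noncollapsed $\mathrm{RCD}(-\delta,n)$ space that has a $\delta$-approximation at $(x,r)$ for every $r\le1$. Let $u:B_1(x)\to\mathbb R^l$ be $\delta$-linear at $(x,1)$, with $|\Delta u|\le\delta$. Then for every $r\le1$ there is $T\in GL(l,\mathbb R)$ such that $Tu$ is $\eta$-linear at $(x,r)$.*

*Proof.* It suffices to treat small $\eta$ and dyadic radii. Normalize $u(x)=0$.

Suppose that $v(x)=0$, that $v$ is $\eta$-linear at $(x,r)$, and that $Av$ is $\eta$-linear at $(x,r/2)$ for a matrix $A$. For each unit vector $e\in\mathbb R^l$ there is a point $a$ with
$$d(x,a)\le r/4+2\eta r,\qquad |v(a)-re/4|\le2\eta r.$$
We also have $|Av(a)|\le d(x,a)+\eta r$. Hence $\|A\|\le1+12\eta+8\eta\|A\|$. For small $\eta$ this gives
$$\|A\|\le2^\alpha.\tag{7}$$

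Suppose that the lemma fails for a sequence $(X_i,x_i,u_i)$ with $\delta_i\to0$. Let $j_i$ be maximal such that suitable matrices $T_{i,j}$ exist at all scales $2^{-j}$ with $j\le j_i$. We take $T_{i,0}=I$. Then $j_i\to\infty$. Put $r_i=2^{-j_i}$, and consider $v_i=r_i^{-1}T_{i,j_i}u_i$ on the rescaled spaces $r_i^{-1}X_i$, which converge to $Y$. By (7),
$$|v_i|\le2\cdot2^{p(1+\alpha)}\ \text{ on }B_{2^p}(x_i)\quad(0\le p\le j_i),\qquad |\Delta v_i|\le\delta_ir_i^{1-\alpha}.$$

By (R4) and (6), a subsequence converges locally uniformly to $A\circ\mathrm{pr}$ for some matrix $A$. The sets $v_i(B_1(x_i))$ are $2\eta$-dense in the unit ball of $\mathbb R^l$, so $A$ is invertible. For large $i$, the map $A^{-1}T_{i,j_i}u_i$ is then $\eta$-linear at $(x_i,r_i/2)$. This contradicts the choice of $j_i$. ∎

### 5.3. A Reifenberg theorem for edges

From now on, $k=n-2\ge1$.

**Proposition 5.2.** *Fix $\beta\in(0,1)$. Let $X_i$ be noncollapsed $\mathrm{RCD}(\kappa_i,n)$ spaces with $\kappa_i\to0$. Let $E_i\subset X_i$ be compact, and let $x_i\in E_i$. Assume:*

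*(a) for all sequences $y_i\in E_i\cap B_2(x_i)$ and $r_i\in(0,10]$, the spaces $(r_i^{-1}X_i,y_i)$ converge to $(Y_\beta,o)$, with $E_i$ converging to the spine;*

*(b) the image of every $\varepsilon(k)$-chart of $E_i$ at $(x_i,1/3)$ contains $B_{1/6}(0)$.*

*Then $x_i\notin\mathcal N(X_i)$ for infinitely many $i$.*

*Proof.* We drop the index $i$. The symbol $o(1)$ denotes quantities that tend to zero as $i\to\infty$, uniformly in the points and radii concerned. The uniformity holds because (a) applies to arbitrary sequences. Constants $C$ depend only on $n$ and $\beta$.

Write the metric of $Y_\beta$ as $|da|^2+d\varrho^2+\varrho^2d\vartheta^2$, where $a\in\mathbb R^k$. Put $\rho=d(\cdot,E)$. The spine is the singular set of $Y_\beta$, so it is preserved by isometries of balls. Hence, by (a), every $o(1)$-approximation at $(y,r)$ matches $E$ with the spine up to an error $o(1)r$, for $y\in E\cap B_2(x)$ and $r\le10$.

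*Step 1: coordinates along $E$.* By (R4), along a subsequence there are harmonic maps $u:B_{20}(x)\to\mathbb R^k$ with $u(x)=0$ that converge uniformly to $\mathrm{pr}$. Lemma 5.1 gives:
$$\text{for }y\in E\cap B_2(x)\text{ and }r\le10,\text{ there is }T\in GL(k,\mathbb R)\text{ such that }Tu\text{ is $o(1)$-linear at }(y,r).\tag{8}$$
For distinct $y,y'\in E\cap B_2(x)$, take $r=2d(y,y')$. Then $|T(u(y')-u(y))|\ge(1-o(1))\,d(y,y')$. So $u$ is injective on $E\cap B_2(x)$.

*Step 2: a regularized distance from $E$.* Choose $c=c(\beta)\le1/10$ so that balls of radius $4c$ centred on $\{\varrho=1\}\subset Y_\beta$ are Euclidean. The functions $\log\varrho$ and $\vartheta$ are harmonic on these balls.

Let $z\in B_1(x)\setminus E$. Apply (a) at a point of $E$ nearest to $z$, at scale $\rho(z)$. By (R4), there is a harmonic function $f_z$ on $B_{3c\rho(z)}(z)$ with $|f_z-\log\rho|=o(1)$.

By the Vitali covering lemma, we can cover $B_1(x)\setminus E$ by balls $B_{c\rho(z_j)}(z_j)$ such that the concentric balls of one fifth the radius are disjoint. By Bishop–Gromov, the doubled balls have bounded overlap and are locally finite away from $E$. Let $\psi_j$ be the corresponding cutoffs from (R4), and put
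$$f=\frac{\sum_j\psi_jf_{z_j}}{\sum_j\psi_j}\qquad\text{on }B_1(x)\setminus E .$$
Near a given point $z$, subtract the constant $\log\rho(z)$ from each $f_{z_j}$. The gradient estimate and the product rule then give
$$|f-\log\rho|=o(1),\qquad|\Delta f|\le C\rho^{-2}.\tag{9}$$

*Step 3: $(u,f)$ is a topological submersion on $B_{1/2}(x)\setminus E$.* Fix $z$ in this set. Let $r=\rho(z)$, and let $y\in E$ be a nearest point to $z$. By (8), some $Tu$ is $o(1)$-linear at $(y,2r)$, with respect to an approximation $\Phi$. Choose a harmonic function $w$ on $B_{cr}(z)$ with $|w-\vartheta\circ\Phi|=o(1)$, and set
$$H=(Tu,\ rf,\ rw):B_{cr}(z)\to\mathbb R^n .$$

Up to an additive constant, $H$ is $o(1)r$-close to $(a,r\log\varrho,r\vartheta)\circ\Phi$. The model map $(a,r\log\varrho,r\vartheta)$ has isometric differential on $\{\varrho=r\}$, and its second derivatives nearby are bounded by $C/r$. Hence, for fixed $\tau\le c/5$ and every $z'\in B_{\tau r}(z)$, the map $H$ is $(C\tau+o(1))$-linear at $(z',4\tau r)$, with model $\mathbb R^n$. By (9), we also have $4\tau r|\Delta H|\le C\tau$.

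By (R3), the ball $B_{\tau r}(z)$ is an $n$-manifold, and all balls $B_s(z')$ with $s\le4\tau r$ are $o(1)s$-close to Euclidean balls. Fix $\tau$ small, and then take $i$ large. Lemma 5.1 then applies to $H$ on the rescaled ball $B_{4\tau r}(z')$, with $Y=\mathbb R^n$ and $\eta=1/10$.

Let $z',z''\in B_{\tau r}(z)$ be distinct, and put $s=2d(z',z'')$. The lemma gives a matrix $T'$ with
$$|T'(H(z'')-H(z'))|\ge s/2-2\eta s>0.$$
So $H$ is injective on $B_{\tau r}(z)$. By invariance of domain, $(u,f,w)$ is a coordinate chart there. In this chart, $(u,f)$ is the projection $\mathbb R^n\to\mathbb R^{n-1}$.

*Step 4: the product structure.* On $B_1(x)$, set $b=e^f$ away from $E$ and $b=0$ on $E$. By (9), $b$ is continuous and $b=(1+o(1))\rho$. Define
$$D=B_{1/10}(0)\subset\mathbb R^k,\qquad U=\{z\in B_{1/2}(x):\ u(z)\in D,\ b(z)<1/10\}.$$
Since $d(x,\cdot)^2=|u|^2+b^2+o(1)$, we have $U\subset B_{1/4}(x)$. Therefore the map
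$$G=(u,b):U\to D\times[0,1/10)$$
is proper.

The restriction of $u$ to $E\cap\bar B_{1/3}(x)$ is an $o(1)$-chart. By (b) and Step 1, the map $u:E\cap U\to D$ is a bijection. Thus each fibre $G^{-1}(a,0)$ is a single point.

Over $D\times(0,1/10)$, the map $G$ is a proper topological submersion whose fibres are $1$-manifolds. Siebenmann's theorem [Sie, §6] says that a proper topological submersion with manifold fibres is a locally trivial bundle. Since the base is contractible, we obtain a trivialization
$$D\times(0,1/10)\times F\cong U\setminus E,$$
where $F$ is a nonempty closed $1$-manifold.

The fibre over $(0,1/20)$ lies within $o(1)$ of the circle $\{a=0,\ \varrho=1/20\}$ in the model. Any two of its points can be joined by a broken geodesic that stays within $1/100$ of this circle, and hence in $U\setminus E$. So $F$ is connected, and $F\cong S^1$.

Extend the trivialization by sending $\{(a,0)\}\times F$ to the point $G^{-1}(a,0)$. The extension is continuous, because $G$ is proper and these fibres are single points. It is also proper and surjective, so it is a quotient map. Hence $U$ is homeomorphic to the product of $D$ with the open cone over $S^1$, that is, to $\mathbb R^n$. ∎

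## 6. Proof of Theorem B

Fix a metric $\mathsf D$ for pointed Gromov–Hausdorff convergence. Let $\mathcal W$ be the family of wedges, pointed at a vertex. For $\beta\in(0,1)$ and $\sigma,\delta>0$, call a compact set $E\subset X$ **$(\beta,\sigma,\delta)$-pinched** if there is $r_0>0$ such that
$$\Big|\frac{\mathcal H^n(B_r(x))}{\omega_nr^n}-\beta\Big|\le\delta,\qquad \mathsf D\big((r^{-1}X,x),\mathcal W\big)\ge\sigma\tag{10}$$
for all $x\in E$ and all $r\le r_0$.

**Claim.** *For all $\beta$ and $\sigma$ there is $\delta(\beta,\sigma)>0$ such that every $(\beta,\sigma,\delta(\beta,\sigma))$-pinched compact subset of $\mathcal N(X)$ has topological dimension at most $n-3$.*

*Proof.* Otherwise there are $(\beta,\sigma,\delta_i)$-pinched sets $E_i\subset\mathcal N(X)$ with $\delta_i\to0$ and $\dim E_i\ge k=n-2$. Let $r_{0,i}\le1$ be the corresponding radii, and put $R_i=r_{0,i}/i$.

Take any $y_i\in E_i$ and $r_i\le R_i$. By (R1), a subsequence of $(r_i^{-1}X,y_i,E_i)$ converges to some $(Y,y,E_\infty)$, where $Y$ is a noncollapsed $\mathrm{RCD}(0,n)$ space. By (10), $E_\infty$ is contained in the set $\mathcal V\cong\mathbb R^l$ of (R2), and $Y$ is not a wedge. Hence
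$$l\le k,\quad\text{and if }l=k\text{ then }Y=Y_\beta\text{ and }\mathcal V\text{ is its spine.}\tag{11}$$

Since the points and radii were arbitrary, there are $\varepsilon_i\to0$ such that $E_i$ has an $\varepsilon_i$-chart into $\mathbb R^k$ at every $(y,r)$ with $r\le R_i$. For large $i$, Proposition 4.1 provides a point $x_i\in E_i$ and a radius $r_{1,i}\le R_i$. Let $X_i$ be $X$ rescaled so that $r_{1,i}$ becomes $i$.

Hypothesis (b) of Proposition 5.2 holds by construction. To check (a), take $y_i\in E_i\cap B_2(x_i)$ and $r_i\le10$ in $X_i$, and pass to a limit as above. For each fixed $R$ and all large $i$, the image of the $\varepsilon_i$-chart at $(y_i,Rr_i)$ contains $B_{Rr_i/2}(0)$. So $E_\infty$ contains isometric copies of arbitrarily large Euclidean $k$-balls centred at $y$. By (11), $Y=Y_\beta$ and $E_\infty$ is the whole spine. This proves (a).

Proposition 5.2 now shows that some $x_i$ is a manifold point. This contradicts $E_i\subset\mathcal N(X)$. ∎

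To finish the proof, for each integer $q\ge1$ choose countably many $\beta$ such that the open intervals with centre $\beta$ and radius $\delta(\beta,1/q)$ cover $(0,1)$. Fix $p\in X$. For these $q,\beta$ and each integer $j\ge1$, let $E_{q,\beta,j}$ be the set of points of $\mathcal N(X)\cap\bar B_j(p)$ that satisfy (10) for all $r\le1/j$, with $\sigma=1/q$ and $\delta=\delta(\beta,1/q)$.

Both conditions in (10) are closed in $x$, so these sets are compact. By the Claim, each has dimension at most $n-3$.

These sets cover $\mathcal N(X)\setminus\boldsymbol\partial X$. Indeed, a point $x$ of this set has $\Theta(x)\in(0,1)$, by (R1) and (R3). Its tangent cones form a compact family of noncollapsed spaces, and none of them is a wedge. The closure of $\mathcal W$ adds only the collapsed space $\mathbb R^{n-2}\times[0,\infty)$. So the tangent cones at $x$ are at positive distance from $\mathcal W$. Hence (10) holds at $x$ for suitable $q$ and $\beta$ and all small $r$.

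The countable closed sum theorem and the monotonicity of dimension [HW, Chapter III] now give
$$\dim\big(\mathcal N(X)\setminus\boldsymbol\partial X\big)\le n-3 .\qquad\blacksquare$$
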